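\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\filtercut}{{\tt FilterCut}}
\newcommand{\filtertest}{{\tt FilterTest}}
\newcommand{\sweep}{{\tt Sweep}}
\newcommand{\probe}{{\tt Probe}}
\newcommand{\refine}{{\tt Refine}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\topK}{\operatorname{top}_K}
\newcommand{\score}{\operatorname{score}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\algbox}[1]{\medskip\noindent\framebox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}\medskip}

\begin{document}

\title{A Local Cheeger Inequality with Linearly Many Queries}
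\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A {\em local partitioning algorithm} is given one vertex of an unknown set with
volume at most $k$ and conductance at most $\phi$, and must find a sparse cut
while reading little of the graph. The known algorithms that work at volume
scale $k$, including the evolving set algorithm of Andersen and Peres,
guarantee conductance no better than $O(\sqrt{\phi\log k})$. The algorithms
that reach Cheeger's bound $O(\sqrt\phi)$ read, and may output, a set of volume
$k^{1+\eps}$. We show that in query complexity both losses can be avoided at
once. For every $\eps>0$ we give an algorithm that makes $O(k\phi^{-\eps})$
queries and outputs a set of volume $O(k)$ and conductance $O(\sqrt\phi)$. For
constant $\phi$ the number of queries is linear, which is optimal. We also show
that the presence of such a set can be detected with only
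$O(k^{1/2+\eps}\phi^{-1/2})$ queries. It follows that the small-set expansion
problem on graphs with $m$ edges can be decided with $O(m^{1/2+\eps})$ queries.
The algorithms contain one exhaustive search, which takes time
$2^{O(k^\eps)}$. A polynomial-time algorithm with the same guarantee would
refute the small-set expansion hypothesis.
\end{abstract}

\section{Introduction}

A {\em local partitioning algorithm} starts at a vertex of a large graph and
looks for a set of small conductance, reading only a part of the graph
comparable to the set it is looking for. Suppose the starting vertex is a
typical member of a set of volume at most $k$ and conductance at most $\phi$.
By analogy with Cheeger's inequality, one hopes to find a set of volume $O(k)$
and conductance $O(\sqrt\phi)$ after exploring a region of volume about $k$. We
call such a guarantee a {\em local Cheeger inequality}.

The first local algorithm, due to Spielman and Teng~\cite{ST}, used truncated
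random walks. Andersen, Chung, and Lang~\cite{ACL} used PageRank to obtain
conductance $O(\sqrt{\phi\log k})$. Andersen and Peres~\cite{AP} used evolving
sets to reduce the work per unit of output volume to $\phi^{-1/2}\polylog n$,
with the same conductance up to replacing $\log k$ by $\log n$. Recent work on
computing PageRank~\cite{CWY,LXYZ} has lowered the running time to $k^{1+o(1)}$.
All of these bounds on the conductance contain a logarithm, so they say nothing
when $\phi$ is a small constant.

Oveis Gharan and Trevisan~\cite{OT} (see also~\cite{AGPT}) and Kwok and
Lau~\cite{KL} removed the logarithm by running the walk for longer. The price is
a factor $k^\eps$ in the volume explored and in the volume of the output. Chan,
Kwok, and Lau~\cite{CKL} gave graphs on which the level sets of random walks
and the evolving set process cannot achieve constant overhead in the volume.
The small-set expansion hypothesis~\cite{RS,RST} rules out doing so in
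polynomial time by any method. It does not say whether the extra exploration is
needed, that is, whether a local Cheeger inequality fails for lack of
information or only for lack of computing power.

In this paper we show that the information is available. Our algorithm
$\filtercut$ makes $O(k\phi^{-\eps})$ queries and returns a set of volume $O(k)$
and conductance $O(\sqrt\phi)$. Its first stage already decides that a set of
this kind exists, and this stage makes only $O(k^{1/2+\eps}\phi^{-1/2})$
queries. Table~\ref{tab:local} compares these bounds with earlier ones.

\begin{table}[h]
\begin{center}\small
\begin{tabular}{|l|lll|}
\hline
algorithm & conductance & volume & cost\\
\hline
{\tt Nibble}~\cite{ST} & $\sqrt{\phi\log^3 n}$ & $k$ & time $k\phi^{-2}$\\
{\tt PageRankNibble}~\cite{ACL} & $\sqrt{\phi\log k}$ & $k$ & time $k\phi^{-1}$\\
{\tt EvoCut}~\cite{AP} & $\sqrt{\phi\log n}$ & $k$ & time $k\phi^{-1/2}$\\
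Li--Xu--Yang--Zhou~\cite{LXYZ} & $\sqrt{\phi\log k}$ & $k$ & time $k^{1+o(1)}$\\
{\tt ParESP}~\cite{OT,AGPT} & $\sqrt{\phi}$ & $k^{1+\eps}$ & time $k^{1+O(\eps)}\phi^{-1/2}$\\
\hline
$\filtercut$ (this paper) & $\sqrt\phi$ & $k$ & $k\phi^{-\eps}$ queries\\
$\filtertest$ (decision only) & $\sqrt\phi$ & $k$ & $k^{1/2+\eps}\phi^{-1/2}$ queries\\
\hline
\end{tabular}
\caption{Local partitioning for a target of volume $k$ and conductance $\phi$.
Constants depending on $\eps$ are omitted, as are polylogarithmic factors in the
time bounds. The last two rows hide no logarithms, but their running time is
$2^{O(k^\eps)}$.}\label{tab:local}
\end{center}
\end{table}

If a walk from some vertex that we meet fails to spread quickly, a standard
sweep finds a small sparse set. Otherwise, a function that is nearly invariant
under the walk is determined by a very sparse random sample of its values. We
recover it with a {\em filter}, a polynomial in the walk operator with signed
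coefficients. Unlike a high power of the walk, a filter is flat near the
eigenvalue $1$. We can therefore guess the target on a sample of size $k^\eps$
and check each guess by estimating entries of the filter.

Listing the set is a second difficulty, because applying the filter to the
sample touches volume $k^{1+\eps}$. We instead raise the sampling rate in
stages, from $\rho$ to about $\sqrt\rho$. A denser sample needs a shorter
filter, which reaches less far. Each stage replaces the current set by the
region of the same volume where the filtered sample is largest, and a quadratic
potential shows that the errors of the stages add up rather than compound.

Several ingredients are borrowed. The bound on the probability of remaining in
a sparse set is from~\cite{OT,KL}. Exhaustive search in a low-dimensional
eigenspace is due to Kolla~\cite{Kolla} and to Arora, Barak, and
Steurer~\cite{ABS}, who also introduced the alternative between small sparse
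sets and few large eigenvalues. Estimating walk probabilities in square-root
time goes back to Goldreich and Ron~\cite{GR}, and we use the bidirectional
method of~\cite{BL,LBG}. Sampling has been used to learn eigenspaces of graphs
that are unions of expanders~\cite{CKKMP,GKLMS}; here nothing is assumed about
the inside of the target. The quadratic potential is the one known for
threshold dynamics~\cite{EO}.

Our results fall short of an efficient local Cheeger inequality. They bound
queries, and the running time is subexponential rather than polynomial. They
also leave the square root in place, and unlike~\cite{ST,ACL,AP} we do not
claim that the output lies mostly inside the target.

The rest of this section states the main theorems. Section~\ref{sec:prelim}
collects facts about PageRank, and Section~\ref{sec:filters} constructs the
filters. Section~\ref{sec:probe} describes the search on a small sample.
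Section~\ref{sec:refine} grows the sample into a set and completes the analysis
of $\filtercut$. Section~\ref{sec:test} treats the decision problem.

\subsection{Main result}

Let $G=(V,E)$ be a finite simple undirected graph without isolated vertices.
For $S\subseteq V$, the {\bf volume} is $\mu(S)=\sum_{x\in S}d(x)$, the number
of edges leaving $S$ is $\partial(S)$, and the {\bf conductance} of a nonempty
set is $\phi(S)=\partial(S)/\mu(S)$. A {\bf query} asks for the degree of a
vertex or for its $i$th neighbor. Answers are stored, so repeated queries are
not counted. Arithmetic on real numbers has unit cost, and logarithms are
natural.

\begin{theorem}\label{thm:main}
There is an absolute constant $M$, and for every $\eps>0$ there is a constant
$C$, such that the following holds. $\filtercut(v,k,\phi)$ takes a starting
vertex $v$, a volume bound $k\ge1$, and a target conductance $\phi\in(0,1)$.
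\begin{enumerate}
\item In expectation it makes at most $Ck\phi^{-\eps}$ queries and runs in time
$2^{O(k^\eps)}$.
\item If $A\subseteq V$ satisfies $\mu(A)\le k$ and $\phi(A)\le\phi$, then there
is a subset $A'\subseteq A$ with $\mu(A')\ge\mu(A)/2$ such that for every
$v\in A'$, with probability at least $2/3$, the output is a set $S$ with
\begin{enumerate}
\item $\phi(S)\le C\sqrt\phi$,
\item $\mu(S)\le Mk$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:test}
With $M$, $C$ and $A'$ as above, $\filtertest(v,k,\phi)$ makes at most
$Ck^{1/2+\eps}\phi^{-1/2}$ queries and runs in time $2^{O(k^\eps)}$, in
expectation.
\begin{enumerate}
\item If $v\in A'$, it accepts with probability at least $2/3$.
\item If every nonempty set of volume at most $Mk$ has conductance greater than
$C\sqrt\phi$, then for every $v$ it rejects with probability at least $2/3$.
\end{enumerate}
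\end{theorem}

The statements are of interest when $Mk$ is less than $\mu(V)/2$. For small
constant $\phi$, the number of queries in Theorem~\ref{thm:main} is optimal. If
$A$ is a connected component and a bounded-degree expander, the algorithm has to
discover $\Omega(k)$ of its vertices in order to name a sparse set.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random walks and PageRank}

For functions on $V$, let $\ip fg=\sum_xd(x)f(x)g(x)$, $\|f\|^2=\ip ff$, and
$\|f\|_1=\sum_xd(x)|f(x)|$. The unit mass at $x$ is $\delta_x=\ind_x/d(x)$. For
a self-adjoint operator $T$ we write $T(x,y)=\ip{\delta_x}{T\delta_y}$, and
$\|f\|_T^2=\ip f{Tf}$ when $T\succeq0$. To {\bf sample from} $f\ge0$ is to choose
$x$ with probability $d(x)f(x)/\|f\|_1$. A function is {\bf explicit} if we hold
a list of its nonzero values and the degrees of the corresponding vertices.

Let $P$ be the transition operator of the lazy walk, and let
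\[
\En(f)=\ip f{(I-P)f}=\frac12\sum_{\{x,y\}\in E}(f(x)-f(y))^2 .
\]
For $\alpha\in(0,1/2]$, the {\bf PageRank operator} is
$W=\alpha(I-(1-\alpha)P)^{-1}$. It satisfies
\begin{equation}\label{eq:W}
W^{-1}=I+\frac{1-\alpha}{\alpha}(I-P),\qquad 0\preceq W\preceq I,\qquad
I-W\preceq\frac1\alpha(I-P).
\end{equation}
It is the transition operator of a reversible chain, the {\bf $W$-walk}, each
step of which is a geometric number of lazy steps and costs $O(1/\alpha)$
queries in expectation. The Dirichlet form of this chain is
\[
\En_W(f)=\ip f{(I-W)f}=\frac12\sum_{x,y}d(x)d(y)W(x,y)(f(x)-f(y))^2.
\]

\subsection{Evaluating polynomials in $W$}

We use the push method of Andersen, Chung, and Lang~\cite{ACL}.

\begin{proposition}\label{prop:push}
Given an explicit $f\ge0$ and $r>0$, one can compute explicit $p,e\ge0$ with
$Wf=p+We$ and $e\le r$, using $O(\|f\|_1/r)$ queries. These include the
adjacency lists of all vertices in the support of $p$.
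\end{proposition}
\begin{proof}
Start with $p=0$ and $e=f$. While some $e(x)>r$, add $\alpha e(x)\ind_x$ to $p$
and replace the term $e(x)\ind_x$ of $e$ by $(1-\alpha)e(x)P\ind_x$. This
preserves $p+We$ and lowers $\|e\|_1$ by at least $\alpha rd(x)$. From then on
$e(x)\ge r/4$, so the vertices that are ever pushed have volume at most
$4\|f\|_1/r$.
\end{proof}

Applying the proposition $\ell$ times gives $f_0=f$ and
$Wf_i=f_{i+1}+We_i$, with $\|f_i\|_1\le\|f\|_1$. We call this {\bf iterated
push}. It costs $O(\ell\|f\|_1/r)$ queries, and for $j\le\ell$,
\begin{equation}\label{eq:push}
W^jf=f_j+\sum_{i<j}W^{j-i}e_i,\qquad 0\le W^jf-f_j\le jr .
\end{equation}
For a polynomial $Q=\sum_jc_jW^j$, let $|Q|=\sum_j|c_j|W^j$. We call
$\sum_j|c_j|$ the {\bf weight} of $Q$. The next lemma is the bidirectional
estimator of~\cite{BL,LBG}.

\begin{lemma}\label{lem:eval}
Let $Q$ have degree at most $\ell$ and weight at most $B$. Let $f\ge0$ be
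explicit, and let $r,\sigma>0$. After $O(\ell\|f\|_1/r)$ queries of
preprocessing, for any given vertex $y$ we can compute estimates of $Qf(y)$ and
of $|Q|f(y)$, each with mean squared error at most $\sigma|Q|f(y)$, using
$O((1+B\ell r/\sigma)\ell/\alpha)$ queries in expectation.
\end{lemma}
\begin{proof}
The preprocessing is iterated push. Run a $W$-walk $X_0=y,X_1,\ldots,X_\ell$ and
let $\xi_j=f_j(y)+\sum_{i<j}e_i(X_{j-i})$. By~\eqref{eq:push},
$\E\xi_j=W^jf(y)$. The random part of $\xi_j$ lies in $[0,\ell r]$ and has mean
at most $W^jf(y)$, so $\xi_j$ has variance at most $\ell r\,W^jf(y)$. Both
$\sum c_j\xi_j$ and $\sum|c_j|\xi_j$ therefore have standard deviation at most
\[
\sum_j|c_j|\sqrt{\ell r\,W^jf(y)}\le\sqrt{B\ell r\,|Q|f(y)} .
\]
Average over $\lceil B\ell r/\sigma\rceil$ independent walks.
\end{proof}

Take $f=\delta_x$, $Q=W^\ell$ and $r=\sqrt{\sigma\alpha}$, and use the median of
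independent estimates of mean squared error $\sigma W^\ell(x,y)/4$. This gives
the following.

\begin{cor}\label{cor:entry}
Let $\sigma\le\alpha$ and $\tau\le1/2$. With probability at least $1-\tau$, we
can estimate $W^\ell(x,y)$ to within $\sqrt{\sigma W^\ell(x,y)}$, using
$O(\ell^2\log(1/\tau)/\sqrt{\sigma\alpha})$ queries in expectation.
\end{cor}

\subsection{From a slow walk to a sparse cut}

The procedure $\sweep(f,J,s)$ runs $J$ steps of iterated push from $f$ with
$r=1/(4sJ)$. Among the nonempty sets $\{f_j\ge u\}$ with $1\le j\le J$ and
$u>1/(8s)$, it returns one of least conductance. Its analysis is a standard
argument (compare~\cite{ABS,KL}).

\begin{lemma}\label{lem:sweep}
Let $f\ge0$ be explicit with $\|f\|_1\le1$. Then $\sweep(f,J,s)$ makes $O(sJ^2)$
queries. If $\|W^Jf\|^2\ge1/s$ and $\|f\|^2\le\Gamma^{2J}/s$, then its output
satisfies $\mu(S)\le8s$ and $\phi(S)\le5\sqrt{\alpha\Gamma}$.
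\end{lemma}
\begin{proof}
By~\eqref{eq:push}, $\|W^Jf\|^2-\|f_J\|^2\le2Jr$, so $\|f_J\|^2\ge1/(2s)$. Since
$f_j=W(f_{j-1}-e_{j-1})$, equation~\eqref{eq:W} gives
\[
\|f_j\|^2+\frac{1-\alpha}\alpha\En(f_j)=\ip{f_j}{f_{j-1}-e_{j-1}}
\le\|f_j\|\,\|f_{j-1}\| .
\]
Hence the norms $\|f_j\|$ are nonincreasing, and with $R_j=\En(f_j)/\|f_j\|^2$,
\[
\prod_{j=1}^J\Big(1+\frac{1-\alpha}\alpha R_j\Big)\le\frac{\|f\|}{\|f_J\|}
\le\sqrt2\,\Gamma^J .
\]
So $R_j\le3\alpha\Gamma$ for some $j$. Let $h=(f_j-1/(8s))_+$. Its support has
volume at most $8s$, and $\|h\|^2\ge\|f_j\|^2-1/(4s)\ge\|f_j\|^2/2$. Thus
$\En(h)\le6\alpha\Gamma\|h\|^2$. By Cauchy--Schwarz,
\[
\int_0^\infty\partial(\{h^2>u\})\,du=\sum_{\{x,y\}\in E}|h(x)^2-h(y)^2|
\le2\sqrt{\En(h)}\,\|h\| ,
\]
while the volumes of the same sets integrate to $\|h\|^2$. One of them has
conductance at most $2\sqrt{6\alpha\Gamma}$.
\end{proof}

\begin{definition}
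A vertex $x$ is {\bf $n$-confined} if $W^{2n}(x,x)\ge e^{-n}$, and
{\bf $n$-free} if $W^{2n}(x,x)\le3e^{-n}$.
\end{definition}

From here on, $n$ denotes a scale and not the number of vertices. To {\bf test}
$x$ at scale $n$, we estimate $W^{2n}(x,x)$ by Corollary~\ref{cor:entry} with
some $\sigma\le\min(\alpha,e^{-n}/4)$, and we {\bf flag} $x$ if the estimate is
at least $2e^{-n}$. When the estimate is accurate, a flagged vertex is
$n$-confined and an unflagged vertex is $n$-free.

\begin{cor}\label{cor:exit}
\begin{enumerate}
\item If $x$ is $n$-confined, then $\sweep(\delta_x,n,e^n)$ returns a set of
volume at most $8e^n$ and conductance at most $7\sqrt\alpha$.
\item If $0\le g\le1$, $\|g\|_1\le K$ and $\|Wg\|^2\ge bK$, then
$\sweep(g/K,1,K/b)$ returns a set of volume at most $8K/b$ and conductance at
most $5b^{-1/4}\sqrt\alpha$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:sweep} with $\Gamma=\sqrt e$ and with $\Gamma=b^{-1/2}$.
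\end{proof}

\section{Filters and sketches}\label{sec:filters}

Fix $\eps\in(0,1/400]$. We prove Theorems~\ref{thm:main} and~\ref{thm:test} with
$61\eps$ in place of $\eps$, which suffices. Constants in $O(\cdot)$ may depend
on $\eps$ unless they are called absolute.

\begin{lemma}\label{lem:filter}
There are $\beta\in(0,1/20)$ and polynomials $q_n$, for $n\ge1$, such that:
\begin{enumerate}
\item $q_n(\lambda)$ is divisible by $\lambda^{2n}$, and has degree at most $3n$
and weight at most $e^{\eps n/3}$.
\item $0\le q_n\le1$ on $[0,1]$, and $q_n\ge1-e^{-\beta n}$ on $[1-\beta,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\kappa\in(0,1/4)$ with $\kappa^{-\kappa}e^{6\kappa}\le e^{\eps/3}$. Let
$\beta=\kappa/6$ and $m=\lfloor\kappa n\rfloor$, and define
\[
q_n(\lambda)=\sum_{j\le m}\binom{2n+m}{j}(1-\lambda)^j\lambda^{2n+m-j}.
\]
The weight is at most
$\sum_{j\le m}\binom{3n}j2^j\le\kappa^{-m}(1+2\kappa)^{3n}\le e^{\eps n/3}$.
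For $\lambda\in[0,1]$, $q_n(\lambda)$ is the probability that a binomial
variable $X$ with parameters $2n+m$ and $1-\lambda$ is at most $m$. If
$\lambda\ge1-\beta$, then
$\Pr[X>m]\le2^{-m-1}\E2^X\le2^{-\kappa n}e^{3\beta n}\le e^{-\beta n}$.
\end{proof}

\subsection{Parameters}\label{sec:param}

Let $\gamma=\eps\beta/2000$ and $c=1/640$. Choose an integer $n_0\ge2$ such that
$\sum_{n\ge n_0}e^{-\beta n}\le1/10$, such that $e^{\eps n}\ge10n$ for
$n\ge n_0$, and such that $\sum_{n\ge n_0}e^{-\eps n}$ is below a small absolute
constant, to be fixed in Section~\ref{sec:mainproof}. Then let $k_0$ be a
sufficiently large constant depending on $\eps$.

Two ranges of the input are easy. If $\phi<1/k$, then $\partial(A)=0$, and a
search from $v$ with budget $O(k)$ finds a connected component of volume at most
$k$. If $\phi\ge1/k$ and either $\phi>\gamma/2$ or $k<k_0$, then $C\sqrt\phi\ge1$
for large $C$, and the set $\{v\}$ will do. In these ranges $\filtertest$
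accepts exactly when the set just described has volume at most $k$. We assume
from now on that
\[
k\ge k_0,\qquad 1/k\le\phi\le\gamma/2,\qquad \alpha=\phi/\gamma .
\]

Let $n^*=\max\{n_0,6\log(1/\alpha)\}$ and $n_1=\lceil(1-\eps)\log k\rceil$, so
that $n_0\le n_1\le\log k$. While $n_i\ge2n^*$, put
$n_{i+1}=\lceil n_i/2\rceil$. The sequence ends at a level $L$ with $n_L<2n^*$,
and all of its terms are at least $n_0$. The {\bf filter} at level $i$ is
\[
Q_i=W^2\prod_{j=i}^Lq_{n_j}(W).
\]

\begin{proposition}\label{prop:filters}
\begin{enumerate}
\item $0\preceq Q_1\preceq Q_2\preceq\dots\preceq Q_L\preceq W^2$.
\item $Q_i$ is divisible by $W^{2n_i}$, and has degree at most $10n_i$ and
weight at most $e^{\eps n_i}$.
\item If $x$ and $y$ are $n_i$-free, then $|Q_i(x,y)|\le3e^{-(1-\eps)n_i}$.
\item If $\En_W(g)\le(\beta/2)\|g\|^2$, then $\|g\|_{Q_1}^2\ge\|g\|^2/4$.
\end{enumerate}
\end{proposition}
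\begin{proof}
Part 1 holds because each factor lies between $0$ and $1$ on the spectrum. Part
2 follows from $\sum_{j\ge i}n_j\le3n_i$. Part 2 implies
$Q_i\preceq e^{\eps n_i}W^{2n_i}$, which gives part 3 for $x=y$, and the general
case follows because $Q_i\succeq0$. In part 4, at least half of $\|g\|^2$ comes
from eigenvalues of $W$ in $[1-\beta,1]$. There the polynomial $Q_1$ is at least
$(1-\beta)^2\cdot9/10\ge1/2$.
\end{proof}

\subsection{Sketches}

Let $\F_K=\{g:\ 0\le g\le1,\ \|g\|_1\le K\}$ be the family of fractional sets of
volume at most $K$. For a function $z$, define
\begin{equation}\label{eq:top}
\topK(z)=\max_{g\in\F_K}\ip gz=\min_{\theta\ge0}\big(\theta K+\|(z-\theta)_+\|_1\big),
\end{equation}
where the equality is linear programming duality. The {\bf score} of $f$ at
level $i$ is
\begin{equation}\label{eq:score}
\score_i(f)=2\topK(Q_if)-\|f\|_{Q_i}^2
=\max_{g\in\F_K}\big(\|g\|_{Q_i}^2-\|g-f\|_{Q_i}^2\big).
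\end{equation}
A large score says that $f$, seen through the filter, is close to a fractional
set that the filter preserves to a substantial extent. The function $f$ itself
may be supported on very few vertices.

\begin{definition}
An explicit function $f\ge0$ is a {\bf $(K,b)$-sketch at level $i$} if
$\|f\|_1\le2K$ and there is a function $f^\flat$ with
\[
\|f-f^\flat\|_1\le Ke^{-2\eps n_i}\qquad\text{and}\qquad\score_i(f^\flat)\ge bK .
\]
\end{definition}

\begin{lemma}\label{lem:step}
Let $f$ be a $(K,b)$-sketch at level $i$, and let $D=e^{\eps n_i}$. If
$g\in\F_K$ satisfies $\ip g{Q_if}\ge\topK(Q_if)-\Delta$, then
$\|g\|_{Q_i}^2\ge bK-2\Delta-4K/D$.
\end{lemma}
\begin{proof}
Since $W$ does not increase $\|\cdot\|_1$, we have
$\|Q_i(f-f^\flat)\|_1\le K/D$. Hence
$\ip g{Q_if^\flat}\ge\topK(Q_if^\flat)-\Delta-2K/D$. Now use
$\|g\|_{Q_i}^2\ge2\ip g{Q_if^\flat}-\|f^\flat\|_{Q_i}^2$.
\end{proof}

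\section{Finding a first sketch}\label{sec:probe}

In this section we describe the subroutine $\probe$, which contains the only
exhaustive search. Throughout the section $Q=Q_1$, the symbol $F$ denotes the
set of $n_1$-free vertices, and $o(\cdot)$ refers to $k\to\infty$ with $\eps$
fixed, uniformly in the graph and in $\phi$.

\begin{theorem}\label{thm:probe}
$\probe(v)$ returns a vertex, returns a pair $(K,f)$ with
$k^{1-7\eps}\le K\le2k$, or fails. It makes $O(k^{1/2+61\eps}\alpha^{-1/2})$
queries in expectation.
\begin{enumerate}
\item For every $v$, with probability at least $9/10$, any vertex it returns is
$n_1$-confined, and in any pair it returns $f$ is a $(K,c/2)$-sketch at level
$1$.
\item If $\mu(A)\le k$ and $\phi(A)\le\phi$, there is $A'\subseteq A$ with
$\mu(A')\ge\mu(A)/2$ such that for every $v\in A'$, with probability at least
$9/10$, the conclusion of part 1 holds and $\probe$ does not fail.
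\end{enumerate}
\end{theorem}

The proof is at the end of the section. We first show that a long walk from $v$
covers a fractional set that the filter preserves. Let
\[
t_1=\lceil100\beta^{-1}\log k\rceil,\qquad t=n_1+t_1,\qquad
\nu_0=W^t\delta_v,\qquad a_0=k^{-1-2\eps}.
\]
Let $W_A=\ind_AW\ind_A$ be the operator of the $W$-walk killed on leaving $A$.
It satisfies $0\preceq W_A\preceq I$. The following lemma is a version of the
escape bound of~\cite{OT}.

\begin{lemma}\label{lem:stay}
The set $A'=\{v\in A:\ \|W_A^t\delta_v\|_1\ge2k^{-\eps}\}$ has volume at least
$\mu(A)/2$.
\end{lemma}
\begin{proof}
By~\eqref{eq:W}, $\En_W(\ind_A)\le\gamma\mu(A)/2$. Let $\Pi$ be the projection
onto the eigenvalues of $W_A$ in $[1-8\gamma,1]$. Then
$\|\ind_A-\Pi\ind_A\|^2\le\mu(A)/16$. For $X\subseteq A$ with
$\mu(X)\ge\mu(A)/2$,
\[
\sqrt{\mu(A)}\,\|\Pi\ind_X\|\ge\ip{\ind_X}{\Pi\ind_A}
\ge\mu(X)-\tfrac14\sqrt{\mu(X)\mu(A)}\ge0.64\,\mu(X),
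\]
so $\|\Pi\ind_X\|^2\ge\mu(X)/5$. Since $t\le102\beta^{-1}\log k$, we have
$(1-8\gamma)^t\ge k^{-\eps/2}$. Therefore
\[
\sum_{v\in X}d(v)\|W_A^t\delta_v\|_1=\ip{\ind_X}{W_A^t\ind_A}
\ge\ip{\ind_X}{W_A^t\ind_X}\ge\tfrac15k^{-\eps/2}\mu(X)\ge2k^{-\eps}\mu(X).
\]
So $X$ meets $A'$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:target}
If $v\in A'$ is $n_1$-free, there are a power of two $K\in[k^{1-7\eps},2k]$ and a
function $g\in\F_K$, supported on $\{\nu_0\ge a_0\}$, with $\|g\|_Q^2\ge cK$.
\end{lemma}
\begin{proof}
Let $u=W_A^{n_1}\delta_v$. Since $0\le u\le W^{n_1}\delta_v$, we have
$\|u\|^2\le3k^{-1+\eps}$. Put $b=3k^{-1+2\eps}$ and $u'=\min(u,b)$, so that
$\|u-u'\|_1\le\|u\|^2/b\le k^{-\eps}$. The function $w=W_A^{t_1}u'$ is supported
on $A$ and satisfies
\[
0\le w\le\min(b,\nu_0),\qquad\|w\|_1\ge k^{-\eps},\qquad
\|w\|^2\ge k^{-1-2\eps}\ge\|u'\|^2/k .
\]
The sequence $\ip{u'}{W_A^ju'}$ is log-convex in $j$, because $W_A\succeq0$.
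Hence
\[
\frac{\ip w{W_Aw}}{\|w\|^2}\ge\Big(\frac{\|w\|^2}{\|u'\|^2}\Big)^{1/(2t_1)}
\ge1-\frac{\log k}{2t_1},
\]
which gives $\En_W(w)\le(\beta/200)\|w\|^2$.

We now cut $w$ into slices $w_a=\min((w-a)_+,a)$, for $a\in2^{\mathbb Z}$. These
are nondecreasing functions of $w$ that sum to $w$. Comparing edge by edge and
vertex by vertex,
\[
\sum_a\En_W(w_a)\le\En_W(w),\qquad\sum_aa\|w_a\|_1\le\tfrac43\|w\|^2,\qquad
\sum_a\|w_a\|^2\ge\tfrac1{16}\|w\|^2 .
\]
The slices with $a^2k<\|w\|^2/64$ contribute at most $\|w\|^2/48$ to the last
sum. The remaining nonzero slices have $k^{-1-\eps}/8\le a<b$, so their number
is $m=O(\log k)$, and they contribute at least $\|w\|^2/24$. By averaging, one of
them satisfies
\[
\frac{200}\beta\En_W(w_a)+a\|w_a\|_1+\frac{\|w\|^2}m\le80\|w_a\|^2 .
\]
Let $g=w_a/a$. It takes values in $[0,1]$ and is supported on the vertices of
$A$ with $\nu_0>a\ge a_0$. Moreover,
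\[
\En_W(g)\le\frac\beta2\|g\|^2,\qquad\|g\|_1\le80\|g\|^2,\qquad
\|g\|_1\ge\|g\|^2\ge\frac{\|w\|^2}{80mb^2}\ge k^{1-7\eps}.
\]
Part 4 of Proposition~\ref{prop:filters} gives $\|g\|_Q^2\ge\|g\|_1/320$. Take
$K$ to be the power of two with $\|g\|_1\le K<2\|g\|_1$.
\end{proof}

We can now describe the search. Let $\omega=1/\max(\nu_0,a_0)$,
$N_1=\lceil k^{11\eps}\rceil$, and $N_2=\lceil k^{36\eps}\rceil$. Given vertices
$x_1,\ldots,x_{N_1}$ and $y_1,\ldots,y_{N_2}$, define for
$T\subseteq\{1,\ldots,N_1\}$
\begin{align*}
f_T&=\frac1{N_1}\sum_{i\in T}\omega(x_i)\delta_{x_i},\\
\widehat\score(K,T)&=2\min_{\theta\ge0}\Big(\theta K+\frac1{N_2}\sum_j
\omega(y_j)\big(Qf_T(y_j)-\theta\big)_+\Big)-\|f_T\|_Q^2 .
\end{align*}
These depend only on the values of $\omega$ at the given vertices and on the
entries $Q(x_i,x_{i'})$ and $Q(x_i,y_j)$.

\algbox{$\probe(v)$:

All estimates use Corollary~\ref{cor:entry} with $\sigma=k^{-1-26\eps}$ and
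$\tau=1/k$.
\begin{enumerate}
\item Sample $x_1,\ldots,x_{N_1},y_1,\ldots,y_{N_2}$ independently from $\nu_0$,
by running $W$-walks of length $t$ from $v$.
\item Test $v$ and all sampled vertices at scale $n_1$. If one is flagged,
return it.
\item Estimate $\nu_0$ at the sampled vertices. Estimate the entries
$Q(x_i,x_{i'})$ and $Q(x_i,y_j)$, by estimating each power of $W$ in $Q$.
\item For every power of two $K\in[k^{1-7\eps},2k]$ and every $T$, compute $f_T$
and $\widehat\score(K,T)$ with the estimates in place of the true values. Call
the computed function $\tilde f_T$.
\item If for some $(K,T)$ we have $\|\tilde f_T\|_1\le2K$ and the computed score
is at least $3cK/4$, return $(K,\tilde f_T)$. Otherwise fail.
\end{enumerate}}

\begin{proof}[Proof of Theorem~\ref{thm:probe}]
There are $O(k^{47\eps}\log k)$ estimates, each costing
$k^{1/2+13\eps}\alpha^{-1/2}\polylog k$ queries in expectation. Each walk in step
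1 costs $O(\alpha^{-1}\log k)$, which is less, since $1/\alpha\le k$. This gives
the bound on the queries.

With probability $1-o(1)$ all estimates are accurate, and we assume this. A
vertex returned in step 2 is then $n_1$-confined. If step 2 returns nothing,
then $v$ and all sampled vertices lie in $F$.

\smallskip\noindent{\bf Estimation errors.}
The weights $\omega$ have relative error
$O(\sqrt{\sigma/a_0})=O(k^{-12\eps})$. For $x,y\in F$ and $j\ge2n_1$, we have
$W^j(x,y)\le3k^{-1+\eps}$, because $0\preceq W^j\preceq W^{2n_1}$. The weight of
$Q$ is at most $k^\eps$, so its entries are estimated to within $k^{-1-10\eps}$.
By Proposition~\ref{prop:filters}, the entries themselves are at most
$3k^{-1+2\eps}$ in absolute value.

Only sets $T$ with $\|f_T\|_1\le5k$ can be returned, and we consider only these.
For such $T$,
\begin{equation}\label{eq:range}
|Qf_T(y)|\le15k^{2\eps}\qquad\text{for all }y\in F,
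\end{equation}
and the values of $Qf_T$ at the sampled vertices are computed with error
$O(k^{-10\eps})$. Since $\omega\le k^{1+2\eps}$, the computed score differs from
$\widehat\score(K,T)$ by $O(k^{1-8\eps})=o(K)$. If $\|\tilde f_T\|_1\le2K$, then
also
\begin{equation}\label{eq:l1}
\|\tilde f_T-f_T\|_1=O(Kk^{-12\eps})\le Ke^{-2\eps n_1}.
\end{equation}

\smallskip\noindent{\bf Sampling errors.}
Let $\pi=\nu_0\,\omega\,\ind_F$, so $0\le\pi\le1$. Fix $x_1,\ldots,x_{N_1}\in F$.
For each $T$ and each $\theta\ge0$, the independent variables
$\omega(y_j)\ind_F(y_j)(Qf_T(y_j)-\theta)_+$ have mean
$\ip\pi{(Qf_T-\theta)_+}$. By~\eqref{eq:range} they lie in $[0,15k^{1+4\eps}]$.
By Hoeffding's inequality, their average is within $k^{1-8\eps}$ of the mean
except with probability $2\exp(-k^{12\eps}/113)$.

Take a union bound over the $2^{N_1}$ sets $T$ and over a grid of values of
$\theta$ in $[0,15k^{2\eps}]$ with spacing $k^{-10\eps}$. The average and the
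mean are both $k^{1+2\eps}$-Lipschitz in $\theta$, and both vanish for larger
$\theta$. So with probability $1-o(1)$, if step 4 is reached, the computed score
of every $(K,T)$ is
\begin{equation}\label{eq:computed}
2\min_{\theta\ge0}\Big(\theta K+\ip\pi{(Qf_T-\theta)_+}\Big)-\|f_T\|_Q^2+o(K).
\end{equation}
Since $\pi\le1$, this is at most $\score_1(f_T)+o(K)$ by~\eqref{eq:top}. A
returned pair therefore has $\score_1(f_T)\ge cK/2$. Together
with~\eqref{eq:l1}, this proves part 1, with $f^\flat=f_T$.

\smallskip\noindent{\bf The search succeeds.}
Let $A'$ be as in Lemma~\ref{lem:stay}, and let $v\in A'$. If $v\notin F$, then
$v$ is flagged. If $\|\nu_0\ind_{F^c}\|_1\ge k^{-10\eps}$, then with probability
$1-o(1)$ some $x_i$ is flagged. Assume neither is the case, and take $K$ and $g$
from Lemma~\ref{lem:target}.

Let $g'=g\ind_F$. As $g\le\nu_0/a_0$, we have
$\|g-g'\|^2\le\|g-g'\|_1\le k^{1-8\eps}=o(K)$. Since $Q\preceq I$, it follows
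that $\|g'\|_Q^2\ge cK-o(K)$. Also $g'\le\pi$, because $\nu_0\omega=1$ on the
support of $g$.

Form $T$ by including each $i$ independently with probability $g'(x_i)$. Then
$f_T$ is an average of $N_1$ independent functions with mean $g'$, and
\[
\E\|f_T-g'\|_Q^2\le\frac1{N_1}\sum_xd(x)g'(x)\,\omega(x)\,Q(x,x)
\le\frac{3Kk^{4\eps}}{N_1}=o(K).
\]
Similarly $\|f_T\|_1$ has mean at most $K$ and variance at most
$K/(a_0N_1)=o(K^2)$. So with probability $1-o(1)$ there is a set $T$ with
$\|f_T-g'\|_Q^2=o(K)$ and $\|f_T\|_1\le3K/2$. For every $\theta\ge0$,
\[
\ip{g'}{Qf_T}\le\theta K+\ip\pi{(Qf_T-\theta)_+}.
\]
By~\eqref{eq:computed}, the computed score of $(K,T)$ is at least
\[
2\ip{g'}{Qf_T}-\|f_T\|_Q^2-o(K)=\|g'\|_Q^2-\|g'-f_T\|_Q^2-o(K)\ge cK-o(K).
\]
Hence step 5 does not fail.
\end{proof}

\section{Growing a sketch into a set}\label{sec:refine}

Applying $Q_i$ to a sketch at every vertex where the result might be large costs
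$Ke^{O(\eps n_i)}$ queries. This is affordable at level $L$ but not at level $1$.
The subroutine $\refine$ moves down one level, and evaluates the filter only on
a random sample.

\begin{theorem}\label{thm:refine}
Let $i<L$, $n=n_i$ and $D=e^{\eps n}$. Let $k^{1-7\eps}\le K\le2k$, and let
$f\ge0$ be explicit with $\|f\|_1\le2K$.
\begin{enumerate}
\item $\refine(K,f,i)$ makes $O(Ke^{-n/12})$ queries in expectation.
\item If $f$ is a $(K,b)$-sketch at level $i$, then with probability
$1-O(1/D)$ it returns either an $n_{i+1}$-confined vertex or a
$(K,b-40/D)$-sketch at level $i+1$. The constant in $O(1/D)$ is absolute.
\end{enumerate}
\end{theorem}

We describe the subroutine and prove the theorem in
Section~\ref{sec:refineproof}. First we use it to prove the main result.

\subsection{$\filtercut$}\label{sec:mainproof}

\algbox{$\filtercut(v,k,\phi)$:

If a subroutine fails, stop. If a subroutine returns a vertex $x$ flagged at
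scale $n$, output $\sweep(\delta_x,n,e^n)$ and stop.
\begin{enumerate}
\item Let $(K,f)=\probe(v)$.
\item For $i=1,\ldots,L-1$, replace $f$ by $\refine(K,f,i)$.
\item Let $D=e^{\eps n_L}$ and write $Q_L=\sum_jc_jW^j$. Run $10n_L$ steps of
iterated push from $f$ with $r=D^{-3}$, and let $\tilde z=\sum_jc_jf_j$.
\item Choose $g\in\F_K$, supported on $\{\tilde z>0\}$, that maximizes
$\ip g{\tilde z}$.
\item Output $\sweep(g/K,1,4K/c)$.
\end{enumerate}}

\begin{proof}[Proof of Theorem~\ref{thm:evocutlike}]
\end{proof}
```

Correction to the last environment above: the paper continues from the box for $\filtercut$ as follows, with the empty proof environment removed.

```latex
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $k\ge1/\phi$, step 1 makes
$O(k^{1/2+61\eps}\phi^{-1/2})=O(k\phi^{-61\eps})$ queries in expectation. The
bounds for the calls in step 2 sum to $O(k)$. Step 3 makes $O(KD^4)$ queries,
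and $n_L<2n^*$ gives $D=O(\alpha^{-12\eps})$. Step 5 makes $O(k)$ queries. A
sweep from a flagged vertex makes $O(e^nn^2)=O(k)$ queries, as $n\le n_1$. The
total is $O(k\phi^{-61\eps})$. Apart from the enumeration of $2^{N_1}$ sets in
$\probe$, the expected running time is polynomial in $k$.

Now let $v\in A'$. We choose $n_0$ so that the failure probabilities in
Theorem~\ref{thm:refine} sum to at most $1/10$, and so that
$40\sum_{i\le L}e^{-\eps n_i}\le c/4$. With probability at least $4/5$, every
subroutine then does what Theorems~\ref{thm:probe} and~\ref{thm:refine} promise.
If one of them returns a vertex, part 1 of Corollary~\ref{cor:exit} shows that
the output has volume at most $8k$ and conductance at most $7\sqrt\alpha$.

Otherwise we reach step 3 with a $(K,b)$-sketch at level $L$, where
$b\ge c/4+40/D$. By~\eqref{eq:push},
$|\tilde z-Q_Lf|\le D\cdot10n_L\cdot r\le1/D$ everywhere. So
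$\ip g{Q_Lf}\ge\topK(Q_Lf)-2K/D$, and Lemma~\ref{lem:step} gives
\[
\|Wg\|^2\ge\|g\|_{Q_L}^2\ge(b-8/D)K\ge cK/4 .
\]
By part 2 of Corollary~\ref{cor:exit}, the output has volume at most
$32K/c\le64k/c$ and conductance $O(\sqrt\alpha)=O(\sqrt\phi)$. Take $M=64/c$.
\end{proof}

\subsection{$\refine$}\label{sec:refineproof}

Write $Q=Q_i$, $Q'=Q_{i+1}$ and $n'=n_{i+1}$. Let $z=Qf$ and $\nu=|Q|f$. Then
$|z|\le\nu$ and $\|\nu\|_1\le2DK$. We know $\|\nu\|_1$ exactly. To sample from
$\nu$, we sample a vertex from $f$, choose $j$ with probability proportional to
the absolute value of the coefficient of $W^j$ in $Q$, and take $j$ steps of the
$W$-walk.

Let $\chi(u)=\min(u_+,1)$, and let $\Theta$ be the set of numbers
$D^{-1}+jD^{-6}$, with $j\ge0$ an integer, that are at most $5D$. Thus
$|\Theta|\le6D^7$. For $\theta\in\Theta$, define
\[
g_\theta=\chi(D(z-\theta)),\qquad w_\theta=\frac{g_\theta}{\max(\nu,1/D)} .
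\]
The function $g_\theta$ is a softened level set of $z$. It vanishes unless
$\nu\ge z>1/D$, so $g_\theta=\nu w_\theta$. Also $0\le w_\theta\le D$.

\algbox{$\refine(K,f,i)$:
\begin{enumerate}
\item Let $N=\lceil D^{15}Ke^{-n/2}\rceil$. Sample $y_1,\ldots,y_N$
independently from $\nu$.
\item Test the first $\lceil D^7\rceil$ of them at scale $n'$, with
$\sigma=e^{-n'}/4$ and $\tau=D^{-8}$. If one is flagged, return it.
\item Using Lemma~\ref{lem:eval} with $r=e^{n/4}$ and $\sigma=D^{-14}$, compute
estimates $Z_j$ of $z(y_j)$ and $Y_j$ of $\nu(y_j)$.
\item For $\theta\in\Theta$, let
\[
\tilde w_{\theta,j}=\frac{\chi(D(Z_j-\theta))}{\max(Y_j,1/D)},\qquad
\tilde f_\theta=\frac{\|\nu\|_1}N\sum_j\tilde w_{\theta,j}\,\delta_{y_j}.
\]
\item Return $\tilde f_\theta$ for the smallest $\theta\in\Theta$ with
$\|\tilde f_\theta\|_1\le(1-D^{-2})K$. If there is none, fail.
\end{enumerate}}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
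We use the following facts. The degree of $Q$ is at most $10n\le D$. Since
$n\ge2n^*$, we have $1/\alpha\le e^{n/12}$ and $e^{-n'}\le\alpha$. Since
$n\le\log k$, we have $K\ge e^{0.9n}$, and hence $N\ge D^{16}$.

The preprocessing in step 3 costs $O(KDe^{-n/4})$ queries. Sampling and
evaluating one $y_j$ costs $O(D^{17}e^{n/4}/\alpha)$ in expectation, for a total
of $O(KD^{32}e^{-n/4}/\alpha)$. As $\eps\le1/400$, this is $O(Ke^{-n/12})$. The
tests cost $O(D^7n^3e^{n/4}\alpha^{-1/2})=O(e^{n/2})$, which is smaller. This
proves part 1.

Let $F$ be the set of $n'$-free vertices. All tests are accurate with
probability $1-O(1/D)$. If $\|\nu\ind_{F^c}\|_1>K/D^5$, each sample lies outside
$F$ with probability at least $1/(2D^6)$. Step 2 then returns an $n'$-confined
vertex with probability $1-O(1/D)$. So assume that
$\|\nu\ind_{F^c}\|_1\le K/D^5$. It follows that
\begin{equation}\label{eq:badmass}
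\|g_\theta\ind_{F^c}\|_1\le K/D^4\qquad\text{for all }\theta\in\Theta .
\end{equation}

\smallskip\noindent{\bf Accuracy of the sample.}
Let $f_\theta=(\|\nu\|_1/N)\sum_jw_\theta(y_j)\delta_{y_j}$ be the sample with
exact weights. It has mean $g_\theta$. We claim that with probability
$1-O(1/D)$, the following hold for all $\theta\in\Theta$.
\begin{enumerate}
\item[(a)] $\|f_\theta\ind_{F^c}\|_1\le K/D^3$.
\item[(b)] $\|\tilde f_\theta-f_\theta\|_1\le K/D^3$.
\item[(c)] $\big|\,\|f_\theta\|_1-\|g_\theta\|_1\big|\le K/(2D^2)$.
\item[(d)] $\|(f_\theta-g_\theta)\ind_F\|_{Q'}^2\le K/D$.
\end{enumerate}
For every $\theta$, the left side of (a) is at most
$(D\|\nu\|_1/N)\,\#\{j:y_j\notin F\}$. This has mean at most $K/D^4$, so
Markov's inequality applies. For (b), we have for every $\theta$
\[
|\tilde w_{\theta,j}-w_\theta(y_j)|\le
\frac{D\,\big(|Z_j-z(y_j)|+|Y_j-\nu(y_j)|\big)}{\max(\nu(y_j),1/D)} .
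\]
By Lemma~\ref{lem:eval}, the right side has conditional mean at most
$2D\sqrt{D^{-14}\cdot D}=2D^{-11/2}$ given $y_j$. So
$\E\max_\theta\|\tilde f_\theta-f_\theta\|_1\le4KD^{-9/2}$, and Markov's
inequality applies again.

For (c), the variance of $\|f_\theta\|_1$ is at most $4D^4K^2/N$. Chebyshev's
inequality and a union bound over $\Theta$ give failure probability
$O(D^{15}/N)=O(1/D)$. For (d), the function $f_\theta\ind_F$ is an average of $N$
independent functions with mean $g_\theta\ind_F$. By part 3 of
Proposition~\ref{prop:filters},
\[
\E\|(f_\theta-g_\theta)\ind_F\|_{Q'}^2
\le\frac{(D\|\nu\|_1)^2}{N}\cdot3e^{-(1-\eps)n'}
\le\frac{12D^5K^2e^{-n/2}}N\le\frac{12K}{D^{10}} .
\]
Markov's inequality and a union bound over $\Theta$ finish the proof of the
claim.

\smallskip\noindent{\bf The choice of threshold.}
Let $m(\theta)=\|g_\theta\|_1$. By (b) and (c), $\|\tilde f_\theta\|_1$ is within
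$K/D^2$ of $m(\theta)$. Since $m(\theta)\le2DK/\theta$, every $\theta\ge4D$ in
$\Theta$ passes the condition in step 5, so that step does not fail. Let
$\theta$ be the value chosen. Then $m(\theta)\le K$, so $g_\theta\in\F_K$.

The set $\{z>1/D\}$ has volume at most $2D^2K$. Hence $m$ changes by at most
$2K/D^3$ between consecutive points of $\Theta$. By the minimality of $\theta$,
either $\theta=1/D$ or $m(\theta)\ge(1-3D^{-2})K$. In both cases
$\theta(K-m(\theta))\le15K/D$. Now use~\eqref{eq:top} with the threshold
$\theta+1/D$, and the pointwise bound $(z-\theta-1/D)_+\le g_\theta(z-\theta)$:
\[
\topK(z)\le(\theta+1/D)K+\ip{g_\theta}{z-\theta}\le\ip{g_\theta}z+16K/D .
\]
By Lemma~\ref{lem:step} and $Q\preceq Q'$,
\[
\|g_\theta\|_{Q'}^2\ge\|g_\theta\|_Q^2\ge(b-36/D)K .
\]

\smallskip\noindent{\bf The new sketch.}
Let $f^\flat=f_\theta\ind_F$. By (a) and (b),
$\|\tilde f_\theta-f^\flat\|_1\le2K/D^3\le Ke^{-2\eps n'}$. By (d)
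and~\eqref{eq:badmass},
\[
\|g_\theta-f^\flat\|_{Q'}\le\sqrt{K/D}+\sqrt{K/D^4}\le2\sqrt{K/D}.
\]
So by~\eqref{eq:score},
\[
\score_{i+1}(f^\flat)\ge\|g_\theta\|_{Q'}^2-\|g_\theta-f^\flat\|_{Q'}^2
\ge(b-40/D)K .
\]
Finally $\|\tilde f_\theta\|_1\le K$ by step 5. Thus $\tilde f_\theta$ is a
$(K,b-40/D)$-sketch at level $i+1$.
\end{proof}

\section{Testing small-set expansion}\label{sec:test}

The algorithm $\filtertest(v,k,\phi)$ runs $\probe(v)$, and accepts unless
$\probe$ fails.

\begin{proof}[Proof of Theorem~\ref{thm:test}]
The number of queries and part 1 are given by Theorem~\ref{thm:probe}. For part
2, suppose that the conclusion in part 1 of Theorem~\ref{thm:probe} holds and
that $\probe$ does not fail. If it returns a vertex, that vertex is
$n_1$-confined. If it returns a sketch, then by~\eqref{eq:score} there is
$g\in\F_K$ with $\|Wg\|^2\ge\|g\|_{Q_1}^2\ge cK/2$. In both cases
Corollary~\ref{cor:exit} shows that $G$ contains a set of volume at most $Mk$
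and conductance at most $C\sqrt\phi$. If there is no such set, $\probe$
therefore fails with probability at least $9/10$.
\end{proof}

This decides a version of the promise problem in the small-set expansion
hypothesis~\cite{RS,RST}, in which the volume has a constant factor of slack.

\begin{cor}\label{cor:sse}
For every $\eps>0$ there is $\eta>0$ such that the following holds for all
$\delta\in(0,1)$. Given $\mu(V)$ and the ability to sample vertices with
probability proportional to degree, one can distinguish the two cases below with
probability at least $2/3$, using
$O\big(\delta^{-1}\log(2/\delta)\,(\delta\mu(V))^{1/2+\eps}\big)$ queries in
expectation.
\begin{enumerate}
\item Some set of volume $\delta\mu(V)$ has conductance at most $\eta$.
\item Every nonempty set of volume at most $M\delta\mu(V)$ has conductance
greater than $1/2$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\eta=1/(4C^2)$. Sample $\lceil6/\delta\rceil$ starting vertices. For each
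of them, take the majority answer of $O(\log(2/\delta))$ runs of
$\filtertest(v,\delta\mu(V),\eta)$. Report case 1 if some majority accepts. In
case 1, one of the starting vertices lies in $A'$ with probability at least
$1-e^{-3}$. With probability at least $9/10$, no majority contradicts the
guarantees of Theorem~\ref{thm:test}.
\end{proof}

The earlier testers for small-set expansion, due to Li and Peng~\cite{LP}, lose
either logarithmic factors in the conductance or a polynomial factor in the
volume. They address distance to the property rather than the promise problem
above, and they are efficient in time. The exponent $1/2$ in
Theorem~\ref{thm:test} cannot be lowered. By the birthday argument of Goldreich
and Ron~\cite{GR2}, a random regular component of volume $k$ cannot be told from
a much larger one with $o(\sqrt k)$ queries. Chiplunkar et al.~\cite{CKKMP}
showed further that distinguishing an $N$-vertex expander from a graph with a
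balanced cut of conductance $\phi$ takes $N^{1/2+\Omega(\phi)}$ queries. This
indicates that the term $\eps$ in the exponent is needed as well.

\end{document}
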